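\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\CP}{\textup{(CP)}}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title{Projections of arbitrary planar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under the continuum hypothesis, Davies found a planar set of Hausdorff dimension one all of whose projections have dimension zero. Slaman asked whether such a set can be constructed in ZFC. We show that it cannot.

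This follows from a stronger result: it is consistent with ZFC that every set $E\subseteq\R^2$, with no regularity assumption, has projections of dimension at least $\frac12\dim E$ in all directions outside a set of Hausdorff dimension zero.

We also show that, in the random real model, the directions in which Marstrand's theorem fails for a given set always have inner measure zero.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The relation between the size of a set and the size of its projections is one of the oldest themes of fractal geometry. Marstrand \cite{Mar} proved that if $E\subseteq\R^2$ is analytic, then almost every orthogonal projection of $E$ has Hausdorff dimension $\min\{1,\dim E\}$, and Kaufman \cite{Kau} gave a proof by energy integrals. If one asks only for dimension $\frac12\dim E$, the exceptional directions form a set of dimension zero. This is due to Oberlin \cite{Obe} and Bourgain \cite{Bou}.

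The regularity of $E$ cannot simply be dropped. Assuming the continuum hypothesis (CH), Davies \cite{Dav} constructed a set of dimension one whose projections \emph{all} have dimension zero. In the constructible universe such a set can even be coanalytic \cite{Ric}. In the other direction, Lutz and Stull \cite{LS} extended Marstrand's theorem to all sets whose Hausdorff and packing dimensions agree, and proved a lower bound for the \emph{packing} dimension of the projections of an arbitrary set. Orponen \cite{Orp} found combinatorial proofs, and Stull \cite{Stu} enlarged the class to sets with optimal oracles. None of these results bounds from below the Hausdorff dimension of the projections of a completely arbitrary set. In a recent problem list, Slaman \cite[Problem 7.1]{OP} asked whether a Davies example exists provably in ZFC.

A related result is the construction by Molter and Yavicoli \cite{MY} of small sets containing every countable pattern, which extends work of Davies, Marstrand and Taylor \cite{DMT}. They take a sequence of scales, each so small that everything done before it is negligible, and give each function of the pattern its own subsequence of scales. This is exactly the mechanism needed for a Davies example (see Proposition \ref{prop:davies}). But it has a cost, because a point of a large set can serve only one direction at each scale. Our proof also involves widely separated scales, for the opposite purpose, to make directions escape every such schedule.

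In this paper we answer Slaman's question in the negative. We isolate a covering principle \CP{} and prove that it implies the theorem of Oberlin and Bourgain for \emph{every} planar set (see Theorem \ref{thm:main}). We then show that \CP{} is consistent with ZFC (see Theorem \ref{thm:model}). Hence the existence of a Davies example is independent of ZFC. So is the existence of a set of positive dimension whose projections have dimension zero in a non-null set of directions (see Corollary \ref{cor:indep}).

We also give a second and much shorter solution. In the random real model, every planar set has projections of dimension $\min\{1,\dim E\}$ in a set of directions of full outer measure (see Theorem \ref{thm:random}). In that model, however, no conclusion for almost every direction is possible.

Several tools are borrowed. The principle \CP{} is modelled on the prism axioms of Ciesielski and Pawlikowski \cite{CP}. The forcing is a tree forcing with norms in the sense of \cite{RS}, and our fusion argument follows \cite{BL}. Lemma \ref{lem:decoy} uses a symmetrization familiar from learning theory \cite{HLW}, and one step of the main proof is the multiplicative weights method \cite{FS}.

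\section{Definitions and notations}

We write $\dim$ for Hausdorff dimension and $\log$ for the logarithm in base $2$. We put
\[
p_\theta(y)=y_1+\theta y_2,\qquad y=(y_1,y_2)\in\R^2,\quad\theta\in\R .
\]
Up to a constant factor this is the orthogonal projection in the direction $(1,\theta)$. By the symmetries of the square, it is enough to prove our lower bounds for $\theta\in[0,1]$.

Points of $[0,1]$ and $[0,1]^2$ are given by binary expansions. Thus $\theta|k$ is a string of length $k$, which we also read as a dyadic rational, and $y|k$ is a closed dyadic square of side $2^{-k}$ containing $y$.

We fix once and for all
\[
T_1=4,\qquad M_n=T_n^{\,n},\qquad T_{n+1}=2^{M_n^3},\qquad \kappa_{n+1}=M_n^4,\qquad P_n(j)=T_n2^{2nj^2}.
\]
Note that
\begin{equation}\label{eq:growth}
P_n(M_n)\le T_{n+1},\qquad \log M_n=o(\kappa_n),\qquad \kappa_n\le T_n,\qquad \log\kappa_{n+1}=4n\log T_n .
\end{equation}

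\begin{definition}
A \emph{$j$-request} is a set of at most $j$ binary strings, each of length at most $j$. There are at most $2^{2j^2}$ of them. Let $\cS_n$ be the set of $M_n$-requests. The \emph{capacity} $\capa\cC$ of a non-empty family $\cC\subseteq\cS_n$ is the largest $j$ such that every $j$-request is contained in a member of $\cC$.
\end{definition}

A union of $t$ many $j$-requests is a $tj$-request. This gives the following.

\begin{observation}\label{obs}
If $\cC=\cC_1\cup\cC_2$ is non-empty, then some $\cC_i$ is non-empty and satisfies $1+\capa\cC_i\ge\frac12(1+\capa\cC)$.
\end{observation}

\begin{definition}
A \emph{budget} is a sequence of integers $0\le m_n\le M_n$. It is \emph{admissible} if $\log m_n/\log T_n\to\infty$.

A \emph{frame} is a countable ordinal $u$ together with sets $\{0\}=F_1\subseteq F_2\subseteq\cdots$ such that $\#F_n\le n$ and $\bigcup_nF_n=u$. We order the \emph{indices} $(\gamma,n)\in u\times\N$ lexicographically. The index $(\gamma,n)$ has \emph{level} $n$, and it is \emph{active} if $\gamma\in F_n$. Let $\Omega$ be the compact space $\prod_{(\gamma,n)}\cS_n$. For $\omega\in\Omega$ we write $\omega_\gamma=(\omega_{\gamma,n})_n$.

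A non-empty closed set $Y\subseteq\Omega$ is \emph{$m$-large} if, for every $\omega\in Y$ and every active index $(\gamma,n)$,
\[
\capa\{\omega'_{\gamma,n}:\ \omega'\in Y\text{ agrees with }\omega\text{ before }(\gamma,n)\}\ge m_n .
\]
It is \emph{large} if it is $m$-large for some admissible $m$.
\end{definition}

\begin{definition}
The \emph{covering principle} \CP{} is the following statement.

Let $w$ be an admissible budget and $\cW=\{S\in\prod_n\cS_n:\#S_n\le w_n\text{ for all }n\}$. Let $A_1,A_2,\dots$ be closed subsets of $\cW\times2^{\N}$, and let $A\subseteq\bigcup_jA_j$ be an arbitrary set that projects onto $\cW$. Then there are a frame, a large set $Y$, a continuous map $f:Y\to2^{\N}$ and an integer $j$ such that
\begin{enumerate}
\item $(\omega_0,f(\omega))\in A_j$ for all $\omega\in Y$;
\item every large subset of $Y$ contains a point $\omega$ with $(\omega_0,f(\omega))\in A$.
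\end{enumerate}
\end{definition}

Finally we recall a standard consequence of Hoeffding's inequality. Given at most $N$ events, each of probability at most $\vartheta$, and $t$ independent samples,
\begin{equation}\label{eq:hoeff}
\EE\,(\text{largest empirical frequency of one of the events})\le\vartheta+\sqrt{(\log N)/t}.
\end{equation}

\section{Countable patterns and small projections}

We first recall how counterexamples arise. By \cite{DMT} or \cite[Section 4]{MY}, there is a set $L\subseteq\R$ of dimension zero that contains a translate of every countable set. The following is essentially the argument of Davies, with $L$ doing the work.

\begin{proposition}\label{prop:davies}
Let $X,\Theta\subseteq\R$ have cardinality $\aleph_1$. There is a set $E\subseteq\R^2$ such that $\dim E\ge\dim X$ and $\dim p_\theta E=0$ for all $\theta\in\Theta$.
\end{proposition}

\begin{proof}
Write $X=\{x_\xi:\xi<\omega_1\}$ and $\Theta=\{\theta_\xi:\xi<\omega_1\}$. Choose $t_\xi$ with $t_\xi+\theta_\zeta x_\xi\in L$ for all $\zeta\le\xi$, and let $E=\{(t_\xi,x_\xi):\xi<\omega_1\}$. Then $E$ projects onto $X$, and $p_{\theta_\zeta}E\setminus L$ is countable for every $\zeta$.
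\end{proof}

\begin{remark}\label{rem:non}
If there is a non-null set of size $\aleph_1$, we obtain a set of dimension at least one whose projections have dimension zero in a non-null set of directions. This applies under CH, and also in the random real model.
\end{remark}

\begin{remark}
Suppose that two well separated projections of a point lie in prescribed unions of $2^{\beta k}$ intervals of length $2^{-k}$. Then the point is confined to about $2^{2\beta k}$ squares of side $2^{-k}$. So a typical point of a set of dimension larger than $2\beta$ must treat different directions at different scales, and only $O(\log k)$ scales up to $2^{-k}$ are essentially different. This is the source of the factor $\frac12$ below. The difficulty is that the prescribed intervals may depend on the direction in an arbitrary way.
\end{remark}

\section{Large sets and large projections}

\subsection{Two lemmas on large sets}

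Fix a frame and a budget $m$. An \emph{$m$-strategy} $\sigma$ assigns to each index $i=(\gamma,n)$ and each $\omega\in\Omega$ an $m_n$-request $\sigma_i(\omega)$. This request must depend only on finitely many entries of $\omega$ before $i$, and it must be empty unless $i$ lies in a fixed finite set of active indices. We say that $\omega$ \emph{obeys} $\sigma$ if $\sigma_i(\omega)\subseteq\omega_i$ for all $i$. This is a clopen condition.

\begin{lemma}\label{lem:game}
Let $X\subseteq\Omega$ be closed. If every $m$-strategy is obeyed by some point of $X$, then $X$ contains an $m$-large set.
\end{lemma}

\begin{proof}
For a finite set $I$ of indices consider the following game. At each $i=(\gamma,n)\in I$, in increasing order, the first player names an $m_n$-request (empty if $i$ is not active), and the second names a member of $\cS_n$ containing it. The second player wins if her moves are the restriction to $I$ of a point of $X$.

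A winning strategy for the first player would be an $m$-strategy that no point of $X$ obeys. So the second player has a winning strategy. Let $W_I$ be the set of its outcomes. Given an outcome, an active index $i=(\gamma,n)\in I$ and an $m_n$-request $U$, there is an outcome that agrees with the given one before $i$ and contains $U$ at $i$.

Let finite sets $I_r$ increase to the set of all indices, and let $Y$ be the set of all limits of subsequences of sequences $\omega^r\in W_{I_r}$. By compactness, $Y$ is a non-empty closed subset of $X$ and it inherits the above property.
\end{proof}

The next lemma hides a strategy among random decoys, using a separate group of decoys for each level.

\begin{lemma}\label{lem:decoy}
Let $Y$ be $a$-large, let $n_0\ge2$, and let $t_n\ge1$ be integers for $n\ge n_0$. Let $x$ be a random variable with finitely many values. To each value attach a budget $m^x$ vanishing below $n_0$, an $m^x$-strategy $\sigma^x$, and sets $G^x_n\subseteq Y$, $n\ge n_0$, which are empty for large $n$. Assume that $(t_{n_0}+\dots+t_n)\max_xm^x_n\le a_n$ for all $n\ge n_0$, and that
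\begin{equation}\label{eq:decoy}
\sum_{n\ge n_0}\sum_jP_{n-1}(j)\ \EE\sup_{\omega\in Y}\frac{\#\{i\le t_n:\ m^{x_i}_{n-1}=j,\ \omega\in G_n^{x_i}\}}{t_n}<1,
\end{equation}
where the $x_i$ are independent copies of $x$. Then for some value $x$ there is a point of $Y$ that obeys $\sigma^x$ and lies in no $G^x_n$.
\end{lemma}

\begin{proof}
Only finitely many levels matter. Take a sample $x$ and, for each $n\ge n_0$, a group $\Delta_n$ of $t_n-1$ further samples, all independent.

We build $\omega$ by recursion on the indices. At $(\gamma,n)$, let $U$ be the union of the requests made there, given the entries already chosen, by the strategies of $x$ and of the members of $\Delta_{n_0},\dots,\Delta_n$. This is an $a_n$-request. Let $\omega_{\gamma,n}$ be the first member of $\cS_n$, in a fixed order, that contains $U$ and keeps the sequence extendable to a point of $Y$. It exists because $Y$ is $a$-large, and extendability passes to limit stages by compactness. The result $\omega\in Y$ obeys $\sigma^x$.

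Fix $n$, and list $x$ and the members of $\Delta_n$ as $x_1,\dots,x_{t_n}$. Let $\omega^i$ be the point obtained when $x_i$ is exchanged with $x$. At levels at least $n$, the rule for choosing entries is symmetric in $x_1,\dots,x_{t_n}$. Hence, given all the samples, $\omega^i$ is determined by the requests that $\sigma^{x_i}$ makes along $\omega^i$ at levels below $n$.

By \eqref{eq:growth}, there are at most $T_{n-1}$ choices for the requests at levels below $n-1$. So the $i$ with $m^{x_i}_{n-1}=j$ produce at most $P_{n-1}(j)$ distinct points. By symmetry,
\[
\PP(\omega\in G_n^x)=\EE\,\frac{\#\{i\le t_n:\omega^i\in G_n^{x_i}\}}{t_n},
\]
and this is at most the $n$-th term of \eqref{eq:decoy}. These probabilities therefore sum to less than one.
\end{proof}

\subsection{Projections in almost every direction}

\begin{theorem}\label{thm:main}
Assume \CP. Then for every set $E\subseteq\R^2$,
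\[
\dim\Big\{\theta:\ \dim p_\theta E<\tfrac12\dim E\Big\}=0 .
\]
\end{theorem}

\begin{proof}
By countable stability it is enough to reach a contradiction from the following assumptions: $E\subseteq[0,1]^2$, the numbers $\beta,\eps\in(0,1)$ satisfy $2\beta+7\eps<\dim E$, and
\[
\Theta=\{\theta\in[0,1]:\dim p_\theta E<\beta\}
\]
has positive dimension.

By a \emph{scale} we mean an integer $k=\lfloor(1+\eps)^i\rfloor$, $i\ge1$. Let $s_n$ be the number of scales up to $\kappa_{n+1}/\eps$, so that $s_n=O(n\log T_n)$. A \emph{datum} at scale $k$ is a pair $c=(v,B)$, where $v$ is a string of length $k$ and $B$ is a family of at most $4\cdot2^{(\beta+\eps)k}$ closed dyadic intervals of length $2^{-k}$ in $[0,2]$. There are at most $2^{2^{k+2}}$ data at scale $k$.

For $\theta\in\Theta$, take dyadic intervals that cover each point of $p_\theta E$ infinitely often and whose lengths $\ell$ satisfy $\sum\ell^\beta\le1$. Round their generations down to scales. We get data $(\theta|k,B^\theta_k)$ such that
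\begin{equation}\label{eq:cover}
\text{every point of }p_\theta E\text{ lies in }\textstyle\bigcup B^\theta_k\text{ for infinitely many scales }k.
\end{equation}

For $c=(v,B)$, let $D(c)$ be the set of dyadic squares of side $2^{-k}$ in $[0,1]^2$ that contain a point $y$ with $p_\theta y\in\bigcup B$ for some $\theta\in[v,v+2^{-k}]$. For $c'=(v',B')$, put $D(c,c')=D(c)\cap D(c')$ if $|v-v'|\ge2^{-\eps k}$, and $D(c,c')=\emptyset$ otherwise. Two strips of width $O(2^{-k})$ with such directions share $O(2^{\eps k})$ squares. Hence, for large $k$,
\begin{equation}\label{eq:two}
\#D(c,c')\le2^{(2\beta+4\eps)k}.
\end{equation}

We will apply \CP{} twice, first to the directions together with their covers, and then to the points of $E$.

\medskip
\noindent\emph{The directions.} Given $S\in\prod_n\cS_n$, the set of $\theta$ with $\theta|\kappa_n\in S_n$ for infinitely many $n$ has dimension zero, by \eqref{eq:growth}. So it does not contain $\Theta$. Apply \CP{} with $w=M$, identifying the space of pairs $(\theta,(B_k)_k)$ with $2^{\N}$. Let $A_j$ be defined by the condition that $\theta|\kappa_n\notin S_n$ for all $n\ge j$. Let $A$ consist of those elements of $\bigcup_jA_j$ with $\theta\in\Theta$ and $B_k=B_k^\theta$ for all $k$.

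We obtain an admissible budget $a$, an $a$-large set $Y$, and data $c_k(\omega)=(\theta(\omega)|k,B_k(\omega))$ depending continuously on $\omega\in Y$, with two properties:
\begin{enumerate}
\item[(Y1)] there is $n_0$ such that $\theta(\omega)|\kappa_n\notin\omega_{0,n}$ for all $\omega\in Y$ and $n\ge n_0$;
\item[(Y2)] every large subset of $Y$ contains $\omega$ with $\theta(\omega)\in\Theta$ and $B_k(\omega)=B_k^{\theta(\omega)}$ for all $k$.
\end{enumerate}

For large $n$ put $K_{n-1}=\lfloor\frac1{10}\log a_n\rfloor$. Then
\[
\log T_n=o(K_{n-1})\qquad\text{and}\qquad K_{n-1}<K_n\le\kappa_{n+1}.
\]
\emph{Block $n$} is the set of scales in $(K_{n-1},K_n]$. It has at most $s_n$ elements. Fix an admissible budget $w$ with $\log w_n=o(K_{n-1})$. We take $n_0$ sufficiently large, and consider only blocks $n\ge n_0$.

A \emph{test} $x$ consists of a budget $m\le w$ vanishing below $n_0$, an $m$-strategy, and sets $\Gamma_k$ of data at scale $k$, all but finitely many of them empty. A point $\omega\in Y$ \emph{passes} the test if it obeys the strategy and $c_k(\omega)\notin\Gamma_k$ for all $k$.

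\medskip
\noindent\textbf{Claim 1.} \emph{There are probability measures $\mu_{k,j}$ on the data at scale $k$, for $k$ in block $n$ and $0\le j\le w_n$, such that every test with
\[
\Phi(\mu,x):=\sum_n\ \sum_{k\text{ in block }n}P_n(m_n)\,\mu_{k,m_n}(\Gamma_k)<\tfrac12
\]
is passed by some point of $Y$.}

\medskip
Call a test \emph{bad} if no point of $Y$ passes it. We need $\mu$ with $\Phi(\mu,x)\ge\frac12$ for all bad $x$. By compactness it is enough to treat finitely many bad tests. By the minimax theorem it is then enough, given a random $x$ with values among them, to find $\mu$ with $\EE\,\Phi(\mu,x)\ge\frac12$.

We use Lemma \ref{lem:decoy} with $t_n=4^{K_{n-1}}\le a_n^{1/5}$. Let $G^x_{n+1}$ be the set of $\omega$ with $c_k(\omega)\in\Gamma_k$ for some $k$ in block $n$, and let $G^x_{n_0}=\emptyset$. The condition on the budgets holds because $w_n=a_n^{o(1)}$. All values of $x$ are bad, so \eqref{eq:decoy} fails. By \eqref{eq:hoeff} this gives
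\[
1\le\sum_n\ \sum_{k\text{ in block }n}\ \sum_{j\le w_n}P_n(j)\Big(\max_c\PP(m_n=j,\ c\in\Gamma_k)+2^{1-K_n/2}\Big).
\]
The error terms add up to at most $\sum_{n\ge n_0}s_n(w_n+1)T_{n+1}2^{1-K_n/2}$. This is less than $\frac12$, since $\log T_{n+1}=o(K_n)$. Taking for $\mu_{k,j}$ the point mass at a maximizing $c$ proves Claim 1.

\medskip
\noindent\emph{The points.} Let $k$ be in block $n$, let $j\le w_n$, and let $z=(Q_1,\dots,Q_r)$ be a possibly empty sequence of dyadic squares of side $2^{-k}$. Let $\mu^z_{k,j}$ be the probability measure on pairs of data that is proportional to
\[
\mu_{k,j}(c)\,\mu_{k,j}(c')\,2^{\#\{i\,:\,Q_i\in D(c,c')\}},
\]
and put
\[
H(k,j,z)=\big\{Q:\ \mu^z_{k,j}\big(Q\in D(c,c')\big)\ge2^{-2\eps k}\big\}.
\]
By \eqref{eq:two}, $\#H(k,j,z)\le2^{(2\beta+6\eps)k}$. We identify the triple $(k,j,z)$ with a binary string of length $O(\log k+\log(j+2)+rk)$.

Let $S$ satisfy $\#S_n\le w_n$ for all $n$. For large $n$ and $k$ in block $n$, the sets $H(k,j,z)$ with $(k,j,z)\in S_n$ contain at most $2^{(2\beta+7\eps)k}$ squares in total. The points that lie in such squares for infinitely many $k$ form a set of dimension at most $2\beta+7\eps$, which therefore does not contain $E$.

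So we may apply \CP{} as before, now with the budget $w$. We obtain a new frame, an admissible budget $b$, a $b$-large set $Z$ and points $y(\eta)$ depending continuously on $\eta\in Z$, such that
\begin{enumerate}
\item[(Z1)] there is $n_1$ such that $y(\eta)|k\notin H(k,j,z)$ whenever $\eta\in Z$, $k$ is in a block $n\ge n_1$, and $(k,j,z)\in\eta_{0,n}$;
\item[(Z2)] every large subset of $Z$ contains $\eta$ with $y(\eta)\in E$.
\end{enumerate}

Choose an admissible budget $m$ with $2m_n\le w_n$ and $m_n^{20}\le b_n$. Take $n_1\ge n_0$ sufficiently large, and reset $m_n=0$ for $n<n_1$. For $k$ in block $n$ we abbreviate $\mu_k=\mu_{k,2m_n}$.

\medskip
\noindent\textbf{Claim 2.} \emph{Let $\sigma$ be an $m$-strategy and $J\ge n_1$. There is a finitely supported probability measure $\lambda$ on the points of $Y$ obeying $\sigma$ such that, for $n_1\le n\le J$,}
\begin{align}
\lambda(c_k=c)&\le2^{m_n^3}\mu_k(c)&&\text{\emph{for all $k$ in block $n$ and all data $c$,}}\label{eq:dom}\\
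\lambda(\theta|\kappa_n=v)&\le T_n^{-3}&&\text{\emph{for all strings $v$ of length $\kappa_n$.}}\label{eq:spread}
\end{align}

These are finitely many linear inequalities. If they have no solution, the separation theorem gives non-negative weights $\varphi_k(c)$ and $\psi_n(v)$ with
\[
\sum_{n,k,c}2^{m_n^3}\mu_k(c)\varphi_k(c)+\sum_{n,v}T_n^{-3}\psi_n(v)\le1<\sum_k\varphi_k(c_k(\omega))+\sum_n\psi_n(\theta(\omega)|\kappa_n)
\]
for every $\omega\in Y$ obeying $\sigma$. For $k$ in block $n$, let $\Gamma_k=\{\varphi_k>1/T_n\}$, and let $U_n=\{\psi_n>1/T_n\}$. Then $\mu_k(\Gamma_k)\le T_n2^{-m_n^3}$ and $\#U_n\le T_n^4$.

Adding $U_n$ to the request of $\sigma$ at $(0,n)$ gives a $2m$-strategy. Together with the sets $\Gamma_k$ it forms a test with
\[
\Phi\le\sum_{n\ge n_1}s_nP_n(2m_n)T_n2^{-m_n^3}<\tfrac12 .
\]
By Claim 1 some $\omega$ passes this test, and by (Y1) it satisfies $\theta(\omega)|\kappa_n\notin U_n$. For this $\omega$ the right-hand side above is at most $\sum_{n\ge n_1}(s_n+1)/T_n<1$. This contradiction proves Claim 2.

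\medskip
Fix $k_0$ so that every scale $k>k_0$ lies in a block $n\ge n_1$ and satisfies $\eps k>\kappa_{n_1}$. For $\omega\in Y$ put
\[
Z(\omega)=\{\eta\in Z:\ y(\eta)|k\notin D(c_k(\omega))\text{ for all scales }k>k_0\}.
\]
Let $X$ be the set of $\omega\in Y$ such that every $m^{10}$-strategy is obeyed by a point of $Z(\omega)$. The relation $\eta\in Z(\omega)$ is closed and $Z$ is compact, so $X$ is closed.

\medskip
\noindent\textbf{Claim 3.} \emph{Every $m$-strategy is obeyed by a point of $X$.}

\medskip
Suppose that this fails for $\sigma$. For each $\omega\in Y$ obeying $\sigma$ there is then an $m^{10}$-strategy $\tau^\omega$ such that
\begin{equation}\label{eq:hit}
\text{every $\eta\in Z$ obeying $\tau^\omega$ has $y(\eta)|k\in D(c_k(\omega))$ for some $k\in(k_0,K_J]$.}
\end{equation}
A finite $J$ suffices here because $Z$ is compact. The same $\tau^\omega$ and $J$ work in a neighbourhood of $\omega$, so by compactness of $Y$ we may take $J$ independent of $\omega$. Let $\lambda$ be given by Claim 2.

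Fix $k$ in a block $n$ with $n_1\le n\le J$, and let $\nu$ be the law of $(c_k(\omega),c_k(\omega'))$ under $\lambda\times\lambda$. Put
\[
\vartheta_k=\begin{cases}T_n^{-3}&\text{if }k<m_n^4,\\ 2^{-\eps k/2}&\text{if }k\ge m_n^4.\end{cases}
\]
We first find $z_k$ such that, with $H_k=H(k,2m_n,z_k)$,
\begin{equation}\label{eq:light}
\nu\big(Q\in D(c,c')\big)\le\vartheta_k^2\qquad\text{for all }Q\notin H_k .
\end{equation}

If $k\ge m_n^4$, then \eqref{eq:dom} gives $\nu\le2^{\eps k}\mu_k\times\mu_k$, and the empty sequence works.

If $k<m_n^4$, start with the empty sequence $z$. By \eqref{eq:dom}, the relative entropy of $\nu$ with respect to $\mu^z=\mu^z_{k,2m_n}$ is at most $2m_n^3$. As long as some $Q$ violates \eqref{eq:light}, append it to $z$. This lowers the relative entropy by
\[
\nu\big(Q\in D(c,c')\big)-\log\Big(1+\mu^z\big(Q\in D(c,c')\big)\Big)\ge T_n^{-6}-2^{1-2\eps k}\ge\tfrac12T_n^{-6},
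\]
where we used $k>K_{n-1}$. Relative entropy is non-negative, so the process stops after at most $4m_n^3T_n^6\le m_n^4$ steps.

In both cases, the string $(k,2m_n,z_k)$ has length at most $m_n^{10}$.

Next, for each $Q\notin H_k$ there is a number $v_Q$ such that the set
\[
C_Q=\big\{\omega:\ Q\in D(c_k(\omega)),\ \ \big|\theta(\omega)|k-v_Q\big|\ge2^{-\eps k}\big\}
\]
has $\lambda(C_Q)\le\vartheta_k$. This is clear if $\lambda(Q\in D(c_k))\le\vartheta_k$. Otherwise take $v_Q=\theta(\omega')|k$, average over the $\omega'$ with $Q\in D(c_k(\omega'))$, and use \eqref{eq:light}.

We now apply Lemma \ref{lem:decoy} to $Z$, starting from level $n_1$, with $t_n=m_n^6$. The random variable is $\omega$, with law $\lambda$. Its strategy is $\tau^\omega$, enlarged at each index $(0,n)$, $n_1\le n\le J$, by the strings $(k,2m_n,z_k)$ with $k$ in block $n$. The common budget is $2m^{10}$, and $(t_{n_1}+\dots+t_n)\,2m_n^{10}\le b_n$.

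For $n_1\le n\le J$, let $G^\omega_n$ be the set of $\eta\in Z$ for which there is a scale $k\in(k_0,K_J]$ such that $Q=y(\eta)|k$ is not in $H_k$ and one of the following holds:
\begin{enumerate}
\item[(a)] $k$ is in block $n$ and $\omega\in C_Q$;
\item[(b)] $\kappa_n<\eps k\le\kappa_{n+1}$ and $\big|\theta(\omega)|k-v_Q\big|<2^{-\eps k}$.
\end{enumerate}
Each case involves at most $s_n$ scales. For each of them we bound the expected supremum, over $\eta$, of the fraction of the $t_n$ samples concerned.

In case (a) with $k<m_n^4$ there are at most $4^k$ events $C_Q$. So \eqref{eq:hoeff} gives the bound $T_n^{-3}+\sqrt{2k/t_n}\le3T_n^{-3}$.

In case (a) with $k\ge m_n^4$, let $r=\lceil8/\eps\rceil$. The probability that some $C_Q$ contains $r$ of the samples is at most $4^kt_n^r2^{-4k}\le2^{-k}$. This gives the bound $r/t_n+2^{-k}\le3T_n^{-3}$.

In case (b), the square $Q$ leaves at most three possibilities for $\theta(\omega)|\kappa_n$. By \eqref{eq:spread} and \eqref{eq:hoeff} we get the bound $3\big(T_n^{-3}+\sqrt{\kappa_n/t_n}\big)\le6T_n^{-3}$.

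There is only one budget, and $P_{n-1}(j)\le T_n$. So the left-hand side of \eqref{eq:decoy} is at most $9\sum_{n\ge n_1}s_nT_n^{-2}<1$. The lemma gives $\omega$, and a point $\eta\in Z$ that obeys the enlarged strategy of $\omega$ and lies in no $G_n^\omega$.

By \eqref{eq:hit}, $Q=y(\eta)|k$ belongs to $D(c_k(\omega))$ for some $k\in(k_0,K_J]$. By (Z1), $Q\notin H_k$. Since $\kappa_{n_1}<\eps k\le\kappa_{J+1}$, either (a) or (b) holds for some $n\in[n_1,J]$. This contradiction proves Claim 3.

\medskip
We can now finish the proof. By Claim 3 and Lemma \ref{lem:game}, $X$ contains a large set. By (Y2) there is $\omega\in X$ whose data are those of a direction $\theta\in\Theta$. By Lemma \ref{lem:game} again, $Z(\omega)$ contains a large set, so by (Z2) there is $\eta\in Z(\omega)$ with $y(\eta)\in E$. Then $p_\theta y(\eta)\notin\bigcup B_k^\theta$ for all scales $k>k_0$, which contradicts \eqref{eq:cover}.
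\end{proof}

\begin{corollary}
Assume \CP. If $E\subseteq\R^2$ has positive dimension, then so does almost every projection of $E$. If $\dim E=2$, then almost every projection has dimension one.
\end{corollary}

\section{Two models of set theory}

\subsection{A model for the covering principle}

Let $\Q$ be the following forcing. A condition is a non-empty tree $p$ of finite sequences $s\in\prod_{l\le n}\cS_l$, $n\ge0$, without terminal nodes. For $s\in p$ of length $n-1$, its \emph{norm} is
\[
\|p,s\|=\frac{\log\big(1+\capa\{S:s^\frown S\in p\}\big)}{\log T_n}.
\]
We require that the minimum of $\|p,s\|$ over the nodes of length $n$ tends to infinity with $n$. The order is inclusion. The generic object is a branch $g\in\prod_n\cS_n$.

Write $q\le_np$ if $q\subseteq p$, the two trees have the same nodes of length at most $n$, and
\begin{equation}\label{eq:norm}
\|q,s\|\ge\min\{n,\|p,s\|\}-2^{-n}\qquad\text{for all }s\in q .
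\end{equation}
If $p_{n+1}\le_np_n$ for all large $n$, then $q=\bigcap_np_n$ satisfies $\|q,s\|\ge\min\{n,\|p_n,s\|\}-2$ for all large $n$. Hence $q$ is a condition.

We say that a node $s\in q$ \emph{decides} a name if the subtree of nodes comparable with $s$ does.

\begin{lemma}\label{lem:single}
Let $p\in\Q$, let $n\ge1$, and let $\dot a$ be a name for an element of the ground model. There are $q\le_np$ and $h$ such that every node of $q$ of length $h$ decides $\dot a$.
\end{lemma}

\begin{proof}
Call a node $s\in p$ of length at least $n$ \emph{good} if there is a condition $q\subseteq p$, all of whose nodes are comparable with $s$, such that \eqref{eq:norm} holds at the nodes extending $s$ and all nodes of some length decide $\dot a$.

Suppose that the good successors of $s$ form a non-empty family of norm at least $\|p,s\|-2^{-n}$. Then the union of their witnesses shows that $s$ is good. So, by Observation \ref{obs}, the bad successors of a bad node $s$ form a non-empty family of norm at least $\|p,s\|-2^{-n}$.

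If there were a bad node, the nodes reached from it through bad nodes would thus generate a condition. Extend this condition to decide $\dot a$. Above a sufficiently long node of the extension all norms are at least $n$, so that node is good, a contradiction.

Hence all nodes of length $n$ are good, and we take the union of their witnesses.
\end{proof}

Applying the lemma in turn to all names for ordinals in a countable elementary submodel shows that $\Q$ is proper.

Let $V$ satisfy CH, and let $(\PP_\xi)_{\xi\le\omega_2}$ be the countable support iteration of $\Q$. Denote the generic branches by $g_\xi$ and the intermediate models by $V_\xi$. We use the following standard facts (see \cite{Abr,BJ}).
\begin{itemize}
\item $\PP_{\omega_2}$ is proper and has the $\aleph_2$-chain condition.
\item For $\xi<\omega_2$ the model $V_\xi$ satisfies CH, and its reals are the values of a fixed set of $\aleph_1$ names.
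\item No new reals appear at limit stages of uncountable cofinality.
\item Over $V_\xi$, the rest of the forcing is again the iteration of $\Q$ of length $\omega_2$.
\end{itemize}
They have a well-known consequence.

\begin{lemma}\label{lem:reflect}
Let $\dot h$ be a name for a function from reals to reals. For all $\xi$ of cofinality $\omega_1$ in some club subset of $\omega_2$, it is forced that the restriction of $\dot h$ to the reals of $V_\xi$ belongs to $V_\xi$.
\end{lemma}

\begin{proof}
Let $\zeta<\omega_2$. By the chain condition there is $\zeta'<\omega_2$ such that, for each of the $\aleph_1$ names $\dot x$ for reals of $V_\zeta$, the real $\dot h(\dot x)$ has a $\PP_{\zeta'}$-name. Let $\xi$ have cofinality $\omega_1$ and be closed under $\zeta\mapsto\zeta'$. The restriction of $\dot h$ is then obtained by evaluating a ground model set of pairs of $\PP_\xi$-names.
\end{proof}

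For a finite set $F$ of coordinates, write $q\le_{F,n}p$ if $q\le p$ and $q|\gamma$ forces $q(\gamma)\le_np(\gamma)$ for every $\gamma\in F$.

\begin{lemma}\label{lem:iter}
Let $p\in\PP_\delta$, let $F\subseteq\delta$ be finite, let $n\ge1$, and let $\dot a$ be a name for an element of the ground model. There are $q\le_{F,n}p$, an integer $h$ and a ground model function $\Psi$ such that $q$ forces $\dot a=\Psi\big((g_\gamma|h)_{\gamma\in F}\big)$.
\end{lemma}

\begin{proof}
We use induction on $\#F$, the case $F=\emptyset$ being trivial. Let $\gamma=\max F$. The extensions of $p$ that decide $\dot a$ are dense below $p$. So there is a $\PP_{\gamma+1}$-name $\dot e$ for such an extension, with $p|(\gamma+1)$ forcing that $\dot e|(\gamma+1)$ lies in the generic filter.

In $V_\gamma$, apply Lemma \ref{lem:single} to $p(\gamma)$ and $\dot e$. This gives names for a tree $\dot t\le_np(\gamma)$ and for a finite function $\dot\varphi$ that reads $\dot e$ from an initial segment of $g_\gamma$. The function $\dot\varphi$ is an element of the ground model. Apply the induction hypothesis to $p|\gamma$, $F\cap\gamma$ and $\dot\varphi$, and call the result $q'$.

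Below $q'{}^\frown\dot t$, the condition $\dot e$ is a function of finitely many entries of the $g_\zeta$, $\zeta\in F$. In particular it has only finitely many possible values. Let $q$ extend $q'{}^\frown\dot t$ by taking, at each coordinate $\zeta>\gamma$, a name for the value of $\dot e(\zeta)$. Its support is countable, and it forces that $\dot e$ is in the generic filter. So $q$ is as required.
\end{proof}

\begin{lemma}\label{lem:rep}
Let $A_*\subseteq\prod_n\cS_n\times2^{\N}$ be closed, and let $p\in\PP_{\omega_2}$ force $(g_0,\dot x)\in A_*$. There are a frame, a large set $Y$ and a continuous map $f:Y\to2^{\N}$ such that
\begin{enumerate}
\item $(\omega_0,f(\omega))\in A_*$ for all $\omega\in Y$;
\item for every large $Y'\subseteq Y$, some extension of $p$ forces that $(g_0,\dot x)=(\omega_0,f(\omega))$ for some $\omega\in Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We build $p=p_1,p_2,\dots$ with $p_{n+1}\le_{U_n,n}p_n$. The finite sets $U_n\ni0$ increase to a set $u$ containing all the supports. At step $n$ we apply Lemma \ref{lem:iter} to one of the following names, in such a way that each task occurs infinitely often.
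\begin{itemize}
\item The name $\dot x|n$.
\item For some $\gamma\in U_n$, the $\PP_\gamma$-name for the following pair: the nodes of $p_n(\gamma)$ of length at most $n$, and the least length beyond which all its norms are at least $n$. Here we use the lemma in $\PP_\gamma$.
\end{itemize}
Let $q$ be the coordinatewise intersection of the $p_n$, and put $\bar g=(g_\gamma)_{\gamma\in u}$.

Below $q$, every digit of $\dot x$ is a function of finitely many entries of $\bar g$. Below $q|\gamma$, every finite part of the tree $q(\gamma)$ is a function of finitely many entries of $\bar g|\gamma$. Moreover, the norms of $q(\gamma)$ are bounded below by a ground model function of the level that tends to infinity.

Identify $u$ with its order type. By diagonalization there are sets $F_n$ making $u$ a frame, and an admissible budget $m$, with the following property. For $\gamma\in F_n$, the condition $q|\gamma$ forces that the successors of every node of $q(\gamma)$ of length $n-1$ have capacity at least $m_n$.

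Let $Y$ be the closed set of those $\omega$ such that, for every finite set $I$ of indices, some extension of $q$ forces $\bar g|I=\omega|I$. The reading of $\dot x$ defines a continuous map $f$ on $Y$. Property (1) holds because $A_*$ is closed. In the same way, for $\omega\in Y$, the sequence $\omega_\gamma$ is a branch of the tree that the reading of $q(\gamma)$ assigns to $\omega|\gamma$.

To see that $Y$ is $m$-large, take $\omega\in Y$, an active index $(\gamma,n)$ and an $m_n$-request $U$. Let $I$ be a finite set of earlier indices containing $(\gamma,1),\dots,(\gamma,n-1)$, and let $r\le q$ force $\bar g|I=\omega|I$. Then $r|\gamma$ forces that $\omega_\gamma|(n-1)$ is a node of $q(\gamma)$, and this node has a successor containing $U$. So some extension of $q$ forces both $\bar g|I=\omega|I$ and $g_\gamma(n)\supseteq U$. Deciding the remaining entries one at a time gives a point of $Y$ with these two properties. Now let $I$ increase and use compactness.

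Finally let $Y'\subseteq Y$ be large. Largeness says that certain projections of compact sets coincide, so it is absolute. For $\gamma\in u$, let $q'(\gamma)$ be a name for the tree of initial segments of
\[
\{\omega_\gamma:\ \omega\in Y',\ \omega|\gamma=\bar g|\gamma\}.
\]
We check by induction on $\gamma$ that $q'|\gamma\le q|\gamma$ and that $q'|\gamma$ forces $\bar g|\gamma$ to extend to a point of $Y'$. If this holds at $\gamma$, then $q'(\gamma)$ is a condition because $Y'$ is large, and it is a subtree of $q(\gamma)$ because $Y'\subseteq Y$. Its generic branch lies in the displayed closed set. Limit stages follow by compactness. So $q'\le q$ forces $\bar g\in Y'$ and $\dot x=f(\bar g)$.
\end{proof}

\begin{theorem}\label{thm:model}
The principle \CP{} holds in $V_{\omega_2}$.
\end{theorem}

\begin{proof}
Suppose that $p$ forces $w$, $(A_j)_j$ and $\dot A$ to be a counterexample. After passing to an intermediate model, we may assume that $w$ and the codes of the $A_j$ are in $V$.

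Consider any frame, large set $Y$ and continuous map $f$ that satisfy clause (1) of \CP{} for some $j$. There is then a large $Y'\subseteq Y$ containing no $\omega$ with $(\omega_0,f(\omega))\in\dot A$. All these objects are coded by reals. Let $\dot h$ be a name for a function that chooses such a $Y'$. Take $\xi$ above the support of $p$ as in Lemma \ref{lem:reflect}.

Work in $V_\xi$, with $p|\xi$ in the generic filter. Since $w$ is admissible, the tree of initial segments of $\cW$ is a condition. Put it at coordinate $\xi$, so that $g_\xi\in\cW$ is forced. Choose a name $\dot x$ and extend the condition so that it forces $(g_\xi,\dot x)\in\dot A\cap A_j$ for some fixed $j$.

Apply Lemma \ref{lem:rep} to the rest of the iteration, obtaining $Y$ and $f$. The set $Y'$ that $\dot h$ assigns to them is coded in $V_\xi$, and it is known there. By the same lemma, some extension forces that $Y'$ contains a point $\omega$ with $(\omega_0,f(\omega))=(g_\xi,\dot x)\in\dot A$. This contradicts the choice of $Y'$.
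\end{proof}

\begin{corollary}\label{cor:indep}
If ZFC is consistent, then each of the following statements is independent of ZFC.
\begin{enumerate}
\item Some planar set of dimension one has projections of dimension zero in all directions.
\item Some planar set of positive dimension has projections of dimension zero in a non-null set of directions.
\end{enumerate}
\end{corollary}

\begin{proof}
Both hold under CH, by \cite{Dav}. Both fail in $V_{\omega_2}$, by Theorems \ref{thm:main} and \ref{thm:model}.
\end{proof}

\subsection{The random real model}

If we ask for many good directions rather than almost all of them, we can recover the full value of the dimension.

\begin{theorem}\label{thm:random}
Add $\aleph_2$ random reals to a model of CH. In the extension, for every $E\subseteq\R^2$, the set
\[
\{\theta:\ \dim p_\theta E<\min\{1,\dim E\}\}
\]
has inner Lebesgue measure zero.
\end{theorem}

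\begin{proof}
Let $V_\xi$ now be generated by the first $\xi$ random reals. Lemma \ref{lem:reflect} holds with the same proof. Let $K\subseteq[0,1]$ be a compact set of positive measure. We have to find a good direction in $K$.

Apply the lemma to a function that assigns, to each code of a $G_\delta$ set not containing $E$, a point of $E$ outside that set. We get $\xi$ such that $K$ is coded in $V_\xi$, and a subset $E'\in V_\xi$ of $E$ whose dimension, computed in $V_\xi$, is at least $\dim E$.

Work in $V_\xi$. The remaining forcing is a measure algebra. Let $\dot\theta$ name the first of the random reals with indices $\xi,\xi+1,\dots$ that falls in $K$. Its distribution is absolutely continuous. Suppose that a condition $N$ forces $\dim p_{\dot\theta}E'<s$, where $s<s'<\min\{1,\dim E'\}$.

Only countably many coordinates are involved. So $N$ is a Borel set of positive measure in a standard probability space, $\dot\theta$ is a Borel map $z\mapsto\theta(z)$, and a forced cover of $p_{\dot\theta}E'$ is a Borel family of $G_\delta$ sets $B^z$ of dimension at most $s$. The Borel set
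\[
\{y:\ p_{\theta(z)}y\in B^z\text{ for almost every }z\in N\}
\]
contains $E'$. By Frostman's lemma it carries a probability measure $\nu$ of finite $s'$-energy. By Fubini's theorem, the image of $\nu$ under $p_{\theta(z)}$ is carried by $B^z$ for almost every $z\in N$.

On the other hand, the image of $\nu$ under $p_\theta$ has finite $s'$-energy for almost every $\theta$ \cite{Kau}, so it vanishes on sets of dimension at most $s$. This contradiction shows that the value $\theta\in K$ of $\dot\theta$ satisfies $\dim p_\theta E\ge\min\{1,\dim E\}$.
\end{proof}

\begin{remark}
By Remark \ref{rem:non}, inner measure cannot be replaced by measure in Theorem \ref{thm:random}. We do not know whether it is consistent that Marstrand's theorem holds in full, that is, with the value $\min\{1,\dim E\}$ in almost every direction, for all planar sets. Our proof of Theorem \ref{thm:main} uses only the fact that two separated projections determine a point, and this cannot give more than the factor $\frac12$.
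\end{remark}

\begin{thebibliography}{99}

\bibitem{Abr} U. Abraham, Proper forcing, in \emph{Handbook of Set Theory}, Springer, 2010, 333--394.

\bibitem{OP} G. Barmpalias, S. Gao, J. He, T. Kihara, A. Nies, T. Slaman, C.-M. Tran, D. Turetsky, P. Welch, L. Yu and H. Zhang, Open problems in mathematical logic, arXiv:2608.26628.

\bibitem{BJ} T. Bartoszy\'nski and H. Judah, \emph{Set Theory: On the Structure of the Real Line}, A K Peters, 1995.

\bibitem{BL} J. E. Baumgartner and R. Laver, Iterated perfect-set forcing, Ann. Math. Logic 17 (1979), 271--288.

\bibitem{Bou} J. Bourgain, The discretized sum-product and projection theorems, J. Anal. Math. 112 (2010), 193--236.

\bibitem{CP} K. Ciesielski and J. Pawlikowski, \emph{The Covering Property Axiom, CPA}, Cambridge University Press, 2004.

\bibitem{Dav} R. O. Davies, Two counterexamples concerning Hausdorff dimensions of projections, Colloq. Math. 42 (1979), 53--58.

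\bibitem{DMT} R. O. Davies, J. M. Marstrand and S. J. Taylor, On the intersections of transforms of linear sets, Colloq. Math. 7 (1960), 237--243.

\bibitem{FS} Y. Freund and R. E. Schapire, Adaptive game playing using multiplicative weights, Games Econom. Behav. 29 (1999), 79--103.

\bibitem{HLW} D. Haussler, N. Littlestone and M. K. Warmuth, Predicting $\{0,1\}$-functions on randomly drawn points, Inform. and Comput. 115 (1994), 248--292.

\bibitem{Kau} R. Kaufman, On Hausdorff dimension of projections, Mathematika 15 (1968), 153--155.

\bibitem{LS} N. Lutz and D. M. Stull, Projection theorems using effective dimension, Inform. and Comput. 297 (2024).

\bibitem{Mar} J. M. Marstrand, Some fundamental geometrical properties of plane sets of fractional dimensions, Proc. London Math. Soc. (3) 4 (1954), 257--302.

\bibitem{MY} U. Molter and A. Yavicoli, Small sets containing any pattern, Math. Proc. Cambridge Philos. Soc. 168 (2020), 57--73.

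\bibitem{Obe} D. M. Oberlin, Restricted Radon transforms and projections of planar sets, Canad. Math. Bull. 55 (2012), 815--820.

\bibitem{Orp} T. Orponen, Combinatorial proofs of two theorems of Lutz and Stull, Math. Proc. Cambridge Philos. Soc. 171 (2021), 503--514.

\bibitem{Ric} L. Richter, Co-analytic counterexamples to Marstrand's projection theorem, preprint, 2023.

\bibitem{RS} A. Ros{\l}anowski and S. Shelah, Norms on possibilities I: forcing with trees and creatures, Mem. Amer. Math. Soc. 141 (1999), no. 671.

\bibitem{Stu} D. M. Stull, Optimal oracles for point-to-set principles, in \emph{Proceedings of STACS 2022}.

\end{thebibliography}

\end{document}
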